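\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\mP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\dif}{\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

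\title[Stationary stochastic Euler flows at the Onsager threshold]{Stationary solutions at the Onsager threshold for the stochastic 3D Euler equations with general multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three dimensional Euler equations forced by an It\^o noise whose coefficient may be constant, linear, or a nonlinear Nemytskii operator. We construct infinitely many ergodic stationary solutions which lie in $C^\beta$, with all moments finite, for every $\beta<1/3$. Stationary solutions were previously known for $\beta<1/280$ and regular additive noise. When the mean energy input is finite and positive, our solutions obey the $4/5$ law and have exactly Kolmogorov's scaling exponents $p/3$. For a noise of spatial regularity $-\sigma\in(-1/2,0]$ we reach every exponent below $(1-2\sigma)/3$, and we show that this threshold is sharp. In the same classes we prove non-uniqueness in law for the Cauchy problem. The proof couples a sequence of damped It\^o equations with a convex integration step which runs on a solution dependent clock and satisfies linear estimates.
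\end{abstract}

\subjclass[2020]{60H15; 35R60; 35Q31; 76F02}
\keywords{stochastic Euler equations, Onsager's conjecture, ergodic stationary solutions, multiplicative noise, Kolmogorov scaling, convex integration}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the incompressible Euler equations on $\T^3=\R^3/\mathbb Z^3$ under a random force which depends on the velocity:
\begin{equation}\label{1}
\begin{aligned}
\dif u+\dv(u\otimes u)\,\dif t+\nabla P\,\dif t&=G(u)\,\dif W=\sum_{k\ge1}G_k(u)\,\dif W^k,\\
\dv u&=0.
\end{aligned}
\end{equation}
Here $P$ is the pressure, the $W^k$ are independent real Brownian motions, and the stochastic integral is It\^o's.

Onsager \cite{Ons49} predicted that the H\"older exponent $1/3$ is the threshold for energy conservation in the deterministic equations. Conservation above $1/3$ was proved by Constantin, E and Titi \cite{CET94}. Below $1/3$ the conjecture was settled by Isett \cite{Ise18}, using the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS13} and the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DaS17}. See \cite{BDSV19} for dissipative solutions, \cite{Ise17} for a single solution having all exponents below $1/3$, \cite{GR24} for two dimensions, and \cite{BV19} for a survey.

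Noise restores uniqueness for some equations \cite{FGP10}, but Hofmanov\'a, Zhu and Zhu \cite{HZZ22a} showed that the stochastic Euler equations remain ill-posed. H\"older solutions for transport noise were built in \cite{HLP24}. H.~L\"u, L.~L\"u and R.~Zhu \cite{LLZ25} reached every exponent below $1/3$ for additive noise with more than $5/2$ derivatives in $L^2$. Their estimates hold up to stopping times, and global solutions are obtained by concatenation. Further results based on stopping times concern the local energy inequality \cite{PT25}, exponents below $1/5$ for certain additive noises of class $C^{2/3}$ \cite{CZ26}. For two dimensions we refer to \cite{LiZ26}.

The statistical theory of turbulence \cite{Kol41} is concerned with a different regime. The fluid is stirred forever, its law is stationary, and the injected energy is removed by the cascade. Onsager's question then reads: \emph{does \eqref{1} have stationary solutions of regularity arbitrarily close to $1/3$?} This calls for bounds which are uniform in time, although the noise is arbitrarily large on some time intervals. Such bounds come from the moment based convex integration of \cite{CDZ24,HZZ22b}, at a high cost in regularity. For additive noise, stationary solutions are known in $H^\vartheta$ for a small $\vartheta>0$ \cite{HZZ22b}, in $C^\beta$ for $\beta<1/(120\cdot7^5)$ \cite{LZ24}, and in $C^\beta$ for $\beta<1/280$ by Kinra and Koley \cite{KK24}, who draw attention to the gap between these exponents and $1/3$. Pappalettera and Triggiano \cite{PT25} construct locally dissipative ergodic solutions for certain forces which are continuous in time, and identify the unboundedness of white noise as a main obstacle to extending their result.

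We answer the question affirmatively, for a wide class of multiplicative noises, and we also find the threshold for noises which are rough in space. Our starting point is the work of H.~L\"u and Y.~Zhu \cite{LZ25} on the Navier--Stokes equations. They do not transform the noise away. At each stage of the iteration they solve a damped It\^o equation whose coefficient involves the previous velocity. They estimate it in moment norms which are uniform in time, and they use that $G$ is Lipschitz for a weak norm in which the perturbations are very small. We keep this strategy. However, in \cite{CDZ24,HZZ22b,LZ25} the new errors depend superlinearly on the old ones, so that higher and higher moments are needed and the frequencies must grow too fast for the exponent $1/3$. Our main new tool, Proposition \ref{p:main}, is a causal convex integration step with the Onsager scaling, which has no smallness hypothesis and whose estimates are \emph{linear} in the size of the input.

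\subsection{Main results}
We call a vector field \emph{solenoidal} if it has zero divergence and zero mean. By $\cC^s$ we denote the Besov space $B^s_{\infty,\infty}$. A sequence of fields is regarded as one $\ell^2$-valued field, see Section \ref{s:not}. Throughout the paper we fix
\[
\sigma\in[0,1/2),\qquad \beta_*:=\frac{1-2\sigma}{3},\qquad \gamma\in(0,\beta_*),\qquad \rho\in[1,3/2),
\]
and we let $\X$ be the closure of the smooth solenoidal fields in $C^\gamma$. The basic case is $\sigma=0$, $\beta_*=1/3$.

\begin{assumption}\label{a:1}
For $u\in\X$, $G(u)=(G_k(u))_{k\ge1}$ is a sequence of solenoidal distributions with
\[
\|G(u)\|_{\cC^{-\sigma}}\le C_G(1+\|u\|_{C^\gamma})^\rho .
\]
For each smooth $\varphi$, the map $u\mapsto\langle G(u),\varphi\rangle$ is continuous from $\X$ to $\ell^2$.
\end{assumption}

The next condition is needed only for probabilistically strong solutions.

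\begin{assumption}\label{a:2}
For $u,v\in\X$ we have $\|G(u)-G(v)\|_{\cC^{-1}}\le C_G\|u-v\|_{\cC^{-3/4}}$.
\end{assumption}

\begin{definition}
Let $I=[0,\infty)$ or $I=\R$. A martingale solution of \eqref{1} on $I$ consists of a stochastic basis, a sequence $W$ of independent Brownian motions on $I$ relative to its filtration, and an adapted process $u$ with paths in $C(I;\X)$, such that almost surely
\[
\langle u(t)-u(s),\varphi\rangle=\int_s^t\langle u\otimes u,\nabla\varphi\rangle\,\dif r+\sum_k\int_s^t\langle G_k(u),\varphi\rangle\,\dif W^k
\]
for all $s\le t$ in $I$ and all smooth solenoidal $\varphi$. A solution on $[0,\infty)$ is probabilistically strong if it is adapted to the augmented filtration of $W$.
\end{definition}

For $I=\R$ it is understood that $W(0)=0$ and that only the increments of $W$ are adapted. We begin with the Cauchy problem.

\begin{theorem}\label{t:1}
Let Assumption \ref{a:1} hold and let $\uin\in C^{\beta_*}$ be solenoidal and deterministic.
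\begin{enumerate}
\item There are infinitely many martingale solutions on $[0,\infty)$ with $u(0)=\uin$, whose velocities have distinct laws, each of which satisfies
\begin{equation}\label{e:mom}
\sup_t\,\E\sup_{s\in[t,t+1]}\|u(s)\|_{C^\beta}^m<\infty\qquad\text{for all }\beta\in(0,\beta_*),\ m\in[1,\infty).
\end{equation}
\item If Assumption \ref{a:2} holds as well, these solutions can be taken probabilistically strong.
\end{enumerate}
\end{theorem}

In particular uniqueness in law fails in the class \eqref{e:mom}. By interpolation, such solutions are continuous in time with values in every $C^\beta$, $\beta<\beta_*$.

As in \cite{HZZ22b,LZ25}, stationarity refers to laws on trajectories. We use the Polish spaces
\[
\mathcal T_I=C(I;\X)\times\{W\in C(I;\R^{\mathbb N}):W(0)=0\}
\]
and the shifts $\mathsf S_t(u,W)=(u(\cdot+t),W(\cdot+t)-W(t))$ on $\mathcal T_\R$.

\begin{definition}
A martingale solution on $\R$ is stationary if the law of $(u,W)$ is invariant under every $\mathsf S_t$. It is ergodic if, in addition, this law gives mass $0$ or $1$ to each shift invariant Borel set.
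\end{definition}

Our principal result is the following.

\begin{theorem}\label{t:2}
Under Assumption \ref{a:1}, there are infinitely many ergodic stationary solutions of \eqref{1}, with distinct laws, which satisfy \eqref{e:mom}.
\end{theorem}

The last theorem shows that $\beta_*$ is optimal and determines the scaling of these solutions. For a stationary solution put $\delta_hu=u(0,\cdot+h)-u(0,\cdot)$ and
\[
S_p(r)=\sup_{|h|\le r}\E\int_{\T^3}|\delta_hu|^p\,\dif x,\qquad
S_\parallel(r)=\frac1{4\pi}\int_{\mathbb S^2}\E\int_{\T^3}(n\cdot\delta_{rn}u)^3\,\dif x\,\dif n .
\]
The mean energy input is $\varepsilon=\frac12\E\sum_k\|G_k(u(0))\|_{L^2}^2\in[0,\infty]$. Let $P_\lambda$ be the smooth frequency cut-off of Section \ref{s:P}. We call the noise \emph{non-degenerate} if, for some $c>0$ and all large $\lambda$,
\begin{equation}\label{e:nd}
\E\sum_k\|P_\lambda G_k(u(0))\|_{L^2}^2\ge c\lambda^{2\sigma}.
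\end{equation}
For $\sigma=0$ this just says that $\varepsilon>0$.

\begin{theorem}\label{t:3}
Let Assumption \ref{a:1} hold.
\begin{enumerate}
\item Every stationary solution with \eqref{e:mom} and \eqref{e:nd} satisfies
\[
\lim_{r\to0}\frac{\log S_p(r)}{\log r}=p\beta_*\qquad\text{for all }p\in(0,\infty).
\]
\item Every stationary solution with \eqref{e:mom} and $\varepsilon<\infty$ satisfies $\lim_{r\to0}S_\parallel(r)/r=-\frac45\varepsilon$.
\item If $G$ does not depend on $u$ and satisfies \eqref{e:nd}, then for $\beta>\beta_*$ there is no stationary solution with paths almost surely in $L^3_{\rm loc}(\R;C^\beta)$.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{t:3} uses the classical flux identities, see \cite{CET94,DR00,BCPW19,Nov24}. What is new is that solutions to which (1) applies exist.

\begin{remark}
The endpoint $\beta=\beta_*$ remains open. We do not claim a pathwise or local energy inequality, nor that our solutions are limits of Leray solutions. For general Nemytskii coefficients we obtain martingale solutions only.
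\end{remark}

Section \ref{s:pre} collects notation and some identities. Section \ref{s:sto} treats the damped It\^o equation through which the noise enters the iteration. In Section \ref{s:stat} we state the main iteration and deduce Theorems \ref{t:1}(1) and \ref{t:2}. The main iteration is proved in Section \ref{s:it}. Theorem \ref{t:1}(2) is proved in Section \ref{s:cauchy} and Theorem \ref{t:3} in Section \ref{s:sharp}.

\subsection{Examples}
Let $\mP$ be the $L^2$-orthogonal projection onto solenoidal fields. It is bounded on each $\cC^s$, and $L^\infty\subset\cC^0$.

\subsubsection{Additive noise}
Solenoidal fields $G_k$ with $\sup_x\sum_k|G_k(x)|^2<\infty$ satisfy both assumptions with $\sigma=0$. This covers every spatially homogeneous solenoidal noise of trace class. If such a noise is not zero, stationary solutions exist below the exponent $1/3$ and do not exist above it.

\subsubsection{Power law forcing}
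Let $(e_{k,i})$, $k\in\mathbb Z^3\setminus\{0\}$, $i=1,2$, be the real Fourier basis of the solenoidal fields. The coefficient $G=(|k|^{\sigma-3/2}e_{k,i})$ satisfies both assumptions and \eqref{e:nd}. The exponent $2\beta_*$ of $S_2$ corresponds to the energy spectrum $|k|^{-5/3+4\sigma/3}$ predicted for randomly stirred fluids by renormalization group arguments \cite{DM79}.

\subsubsection{Linear multiplicative noise}
Let $G_k(u)=\mP(f_k+b_ku)$, where $\sup_x\sum_k|f_k(x)|^2<\infty$ and the $b_k$ are matrix fields with $\sum_k\|b_k\|_{C^1}^2<\infty$. Multiplication by a $C^1$ function is bounded on $\cC^{-3/4}$, so both assumptions hold with $\sigma=0$.

\subsubsection{Nemytskii coefficients}
Let $G(u)=\mP f(\cdot,u(\cdot))$, where $f:\T^3\times\R^3\to\ell^2(\R^3)$ is continuous and $|f(x,y)|\le C(1+|y|)^\rho$. Then Assumption \ref{a:1} holds with $\sigma=0$. If $f$ is uniformly Lipschitz in $y$ and $u$ is replaced by its convolution with a smooth kernel, Assumption \ref{a:2} holds too.

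\section{Preliminaries}\label{s:pre}

\subsection{Notations}\label{s:not}
The symbol $\lesssim$ hides a universal constant. Our conventions are
\[
(\nabla f)^{ij}=\partial_if^j,\qquad(\dv B)^j=\partial_iB^{ij},\qquad(f\otimes g)^{ij}=f^ig^j,
\]
so that $\dv(f\otimes g)=f\cdot\nabla g$ if $\dv f=0$. For a sequence $H=(H_k)$ we put $|H(x)|^2=\sum_k|H_k(x)|^2$, and all norms of $H$ are formed with this modulus. A field has \emph{degree at most $\lambda$} if its Fourier coefficients vanish for $|k|>\lambda$. For a real process $f$, and for a process $u$ with values in a normed space $E$, we write
\[
\nn f_m=\sup_{t\ge0}\Big(\E\sup_{s\in[t,t+1]}|f(s)|^m\Big)^{1/m},\qquad \nn u_{E,m}=\nn{\,\|u\|_E\,}_m .
\]

\subsection{The operator $P_\lambda$}\label{s:P}
Fix a smooth radial $\chi:\R^3\to[0,1]$ with $\chi(k)=1$ for $|k|\le1$ and $\chi(k)=0$ for $|k|\ge2$. The multiplier $P_\lambda$ with symbol $\chi(k/\lambda)$ is the convolution with $K_\lambda=\lambda^3K(\lambda\,\cdot)$, where $K$ is a Schwartz function of integral one. Set $\Delta_0=P_1$, $\Delta_j=P_{2^j}-P_{2^{j-1}}$ and $\|f\|_{\cC^s}=\sup_{j\ge0}2^{js}\|\Delta_jf\|_{L^\infty}$. Then
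\begin{equation}\label{e:tail}
\|(P_{\lambda'}-P_\lambda)f\|_{\cC^{-1}}\lesssim\lambda^{-1-s}\|f\|_{\cC^s},\qquad\lambda'\ge\lambda\ge1,\quad |s|\le1 .
\end{equation}
If $f$ has degree at most $8\lambda$, Bernstein's inequalities give $\|\nabla f\|_{L^m}\lesssim\lambda\|f\|_{L^m}$ and $\|f\|_{L^\infty}\lesssim\lambda^{3/m}\|f\|_{L^m}$, uniformly in $m\in[1,\infty]$. We also have, for $\dv u=0$,
\begin{align}
\|u\cdot\nabla P_\lambda B-P_\lambda(u\cdot\nabla B)\|_{L^m}&\lesssim\|\nabla u\|_{L^\infty}\|B\|_{L^m},\label{e:com}\\
\|P_\lambda f\otimes P_\lambda f-P_\lambda(f\otimes f)\|_{L^\infty}&\lesssim\lambda^{-2}\|\nabla f\|_{L^\infty}^2.\label{e:cet}
\end{align}
Indeed, the first commutator equals $\int\nabla K_\lambda(y)\cdot(u(x)-u(x-y))B(x-y)\,\dif y$. The value of the second at $x$ is unchanged when $f$ is replaced by $f-f(x)$, as observed in \cite{CET94}.

\subsection{Inverse divergence operators $\cR$ and $\cA$}
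For a vector field $f$ of mean zero let
\begin{align*}
(\cR f)^{ij}&=\Delta^{-1}(\partial_if^j+\partial_jf^i)-\tfrac12(\delta_{ij}+\partial_i\partial_j\Delta^{-1})\Delta^{-1}\dv f,\\
(\cA f)^{ij}&=\Delta^{-1}(\partial_if^j-\partial_jf^i).
\end{align*}
The matrix $\cR f$ is symmetric and $\dv\cR f=f$ \cite{DS13}. The matrix $\cA f$ is antisymmetric, and $\dv\cA f=f$ if $f$ is solenoidal. Estimating each dyadic block separately, we get for $f$ of degree at most $2\lambda$, $\lambda\ge2$, and for any matrix field $B$,
\begin{equation}\label{e:A}
\|\cA f\|_{L^\infty}\lesssim\log\lambda\,\|f\|_{\cC^{-1}},\qquad\|\mP\dv B\|_{\cC^{-1}}\lesssim\|B\|_{L^\infty}.
\end{equation}
The operators $\mP$, $\cR\dv$, $\cA\mP\dv$ and $\nabla^2\Delta^{-1}$ have symbols which are homogeneous of degree zero and smooth off the origin. By the Calder\'on--Zygmund theorem \cite[Chapter II]{Ste70} and transference,
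\begin{equation}\label{e:CZ}
\text{their norms on $L^p(\T^3)$ are $\lesssim p$ for $2\le p<\infty$.}
\end{equation}

\begin{lemma}\label{l:id}
Let $v,f$ be smooth vector fields with $\dv v=0$, and let $B$ be a smooth matrix field. Then
\begin{equation}\label{e:i1}
v\cdot\nabla\dv B=\dv\big(v\cdot\nabla B-(\nabla v)^TB\big).
\end{equation}
If $B$ is antisymmetric, then $\dv B$ is solenoidal and
\begin{equation}\label{e:i2}
(\dv B)\cdot\nabla f=\dv(B\nabla f).
\end{equation}
If $B$ is antisymmetric and $\Phi$ is a volume preserving diffeomorphism of $\T^3$ with Jacobian matrix $J=(\nabla\Phi)^T$, then
\begin{equation}\label{e:i3}
\dv\big(J^{-1}B(\Phi)J^{-T}\big)=J^{-1}(\dv B)(\Phi).
\end{equation}
\end{lemma}

\begin{proof}
The first two identities follow from the product rule, since $\partial_i\partial_lv^i=0$ and, for antisymmetric $B$, $B^{il}\partial_i\partial_lf=0$. The columns $\tau_1,\tau_2,\tau_3$ of $J^{-1}$ are the pull-backs of the coordinate fields by $\Phi$. So they are divergence free, they commute, and $\tau_i\cdot\nabla(h\circ\Phi)=(\partial_ih)\circ\Phi$. Therefore
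\[
\dv\big(B^{il}(\Phi)\,\tau_i\otimes\tau_l\big)=(\partial_iB^{il})(\Phi)\,\tau_l+B^{il}(\Phi)\,\tau_i\cdot\nabla\tau_l .
\]
The last term vanishes because $\tau_i\cdot\nabla\tau_l$ is symmetric in $i,l$.
\end{proof}

\section{Stochastic convolution}\label{s:sto}

Our approximate solutions are continuous adapted triples $(u,R,\Gamma)$ of finite degree, with $u$ and all $\Gamma_k$ solenoidal, which satisfy
\begin{equation}\label{e:ER}
\dif u+\mP\dv(u\otimes u)\,\dif t=\mP\dv R\,\dif t+\Gamma\,\dif W .
\end{equation}
The matrix $R$ need not be symmetric. We measure $(u,R)$ at frequency $\lambda$ by a single quantity, which plays the role of an inverse turnover time:
\[
a_\lambda[u,R](t):=1+\|\nabla u(t)\|_{L^\infty}+\lambda\|R(t)\|_{L^\infty}^{1/2}.
\]
In this section we show how to change the coefficient $\Gamma$ and the initial value. We do so by adding a stochastic convolution which is transported by $u$ and damped at a random rate.

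\begin{lemma}\label{l:OU}
Let $\kappa\ge1$ and $f$ be continuous adapted processes with values in $\R$ and $\ell^2(\R^n)$, with $|f|\le\kappa^{3/2}$. Let $\dif y=-\kappa y\,\dif t+f\,\dif W$, where $y(0)\in\R^n$ is deterministic. Then for $m\ge4$,
\[
\nn y_m^m\le C_mD,\qquad D:=|y(0)|^m+\nn\kappa_{m+1}^{m+1}.
\]
\end{lemma}

\begin{proof}
By Young's inequality, $\kappa^3|y|^{m-2}\le\epsilon\kappa|y|^m+C_{m,\epsilon}\kappa^{m+1}$. So It\^o's formula gives
\[
\dif|y|^m\le\big(-\kappa|y|^m+C_m\kappa^{m+1}\big)\dif t+\dif N,\qquad\dif\langle N\rangle\le m^2\kappa^3|y|^{2m-2}\dif t,
\]
where $N$ is a local martingale. The following steps are justified by localization and Fatou's lemma. Multiplying by $e^t$ and using $\kappa\ge1$, we find $\sup_t\E|y(t)|^m\le C_mD$. Integrating over $[t,t+1]$, we then find $\E\int_t^{t+1}\kappa|y|^m\le C_mD$, hence also $\E\int_t^{t+1}\kappa^3|y|^{m-2}\le C_mD$. By the Burkholder--Davis--Gundy inequality,
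\[
\E\sup_{[t,t+1]}|N-N(t)|\le C_m\E\Big(\sup_{[t,t+1]}|y|^m\int_t^{t+1}\kappa^3|y|^{m-2}\Big)^{1/2}\le\frac12\E\sup_{[t,t+1]}|y|^m+C_mD .
\]
Inserting this in the inequality for $|y|^m$ proves the lemma.
\end{proof}

\begin{proposition}\label{p:sto}
Let $\lambda\ge2$ and let $(u,R,\Gamma)$ solve \eqref{e:ER}, with $u$ and $R$ of degrees at most $2\lambda$ and $4\lambda$. Let $z_0$ be a deterministic solenoidal field and $H$ a continuous adapted sequence of solenoidal fields, both of degree at most $2\lambda$. Let $\kappa\ge1$ be continuous and adapted, with
\[
\lambda^2\|\cA H(t)\|_{L^\infty}\le\kappa(t)^{3/2}.
\]
Then there are $z$ and $\bar R$, of degrees at most $4\lambda$ and $8\lambda$, such that $z(0)=z_0$ and $(u+z,\bar R,\Gamma+H)$ solves \eqref{e:ER}. On $[0,t]$ they depend only on $W$ and the data on $[0,t]$. For every $m\ge4$ there is a process $b$ such that
\begin{gather}
a_\lambda[u+z,\bar R]\lesssim a_\lambda[u,R]+b,\qquad\lambda\|z\|_{L^\infty}+\lambda^2\|z\|_{\cC^{-1}}\lesssim b,\label{e:s1}\\
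\nn b_m\le C_m\lambda^{3/m}\big(\lambda^2\|\cA z_0\|_{L^\infty}+\nn\kappa_{m+1}^{1+1/m}\big).\label{e:s2}
\end{gather}
Neither $(z,\bar R)$ nor the constants in \eqref{e:s1} depend on $m$.
\end{proposition}

\begin{proof}
Let $X_t$ be the flow of $u$, defined pathwise with $X_0(x)=x$. It is adapted, smooth in $x$ and volume preserving. The formula
\[
Y(t)=e^{-\int_0^t\kappa}\Big(\cA z_0+\int_0^te^{\int_0^s\kappa}\,(\cA H)(s)\circ X_s\,\dif W_s\Big)
\]
defines a continuous $H^2(\T^3)$-valued process of antisymmetric matrices. Put $B(t)=Y(t)\circ X_t^{-1}$. The product rule for $\langle B,\varphi\rangle=\langle Y,\varphi\circ X_t\rangle$ shows that, in the sense of distributions,
\[
\dif B+(u\cdot\nabla B+\kappa B)\,\dif t=\cA H\,\dif W,\qquad B(0)=\cA z_0 .
\]
Let $\bar B=P_{2\lambda}B$ and $z=\dv\bar B$. Then $z$ is solenoidal, $z(0)=z_0$, and
\[
\dif z=-\mP\dv\big(P_{2\lambda}(u\cdot\nabla B)+\kappa\bar B\big)\dif t+H\,\dif W .
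\]
By \eqref{e:i1} and \eqref{e:i2}, the triple $(u+z,\bar R,\Gamma+H)$ solves \eqref{e:ER} with
\[
\bar R=R+\big(u\cdot\nabla\bar B-P_{2\lambda}(u\cdot\nabla B)\big)-\kappa\bar B-(\nabla u)^T\bar B+\bar B\nabla u+z\otimes z .
\]
Every term here has degree at most $8\lambda$. Set $b=\kappa+\lambda^{2+3/m}\|B\|_{L^m}$. Bernstein's inequalities and \eqref{e:com} give
\[
\lambda^2\|\bar B\|_{L^\infty}+\lambda\|z\|_{L^\infty}+\|\nabla z\|_{L^\infty}\lesssim b,\qquad\lambda^2\|\bar R-R\|_{L^\infty}\lesssim b\|\nabla u\|_{L^\infty}+b^2 .
\]
With \eqref{e:A}, this implies \eqref{e:s1}. Finally $\|B\|_{L^m}=\|Y\|_{L^m}$. We apply Lemma \ref{l:OU} to $y=\lambda^2Y(\cdot,x)$ and integrate in $x$ to obtain \eqref{e:s2}.
\end{proof}

\section{Construction of non-unique stationary solutions}\label{s:stat}

\subsection{Parameters and set-up of the iteration}\label{s:setup}
The convex integration step is the following deterministic statement. It uses no equation for $u$, and no regularity in time beyond continuity.

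\begin{proposition}[Main iteration]\label{p:main}
Let $\lambda\ge16$ and $M\ge2$ be integers and let $\lambda'=M^3\lambda$. Let $u$ and $R$ be continuous paths on $[0,\infty)$, of degrees at most $4\lambda$ and $8\lambda$, with $u$ solenoidal. Then there are continuous paths $u'$ and $R'$, of degrees at most $2\lambda'$ and $4\lambda'$, such that $u'$ is solenoidal, $u'(0)=u(0)$,
\begin{equation}\label{e:m1}
\partial_t(u'-u)+\mP\dv(u'\otimes u'-u\otimes u)=\mP\dv(R'-R),
\end{equation}
and at each time $t\ge0$
\begin{equation}\label{e:m2}
M^{-2}a_{\lambda'}[u',R']+\lambda\|u'-u\|_{L^\infty}+\lambda^2\|u'-u\|_{\cC^{-1}}\lesssim(\log\lambda)^2\sup_{[(t-1)^+,\,t]}a_\lambda[u,R].
\end{equation}
The restriction of $(u',R')$ to $[0,t]$ is a Borel function of the restriction of $(u,R)$ to $[0,t]$.
\end{proposition}

The proof is given in Section \ref{s:it}. Applied pathwise, the proposition turns a solution $(u,R,\Gamma)$ of \eqref{e:ER} into a solution $(u',R',\Gamma)$. We use it with $M=2^q$ and
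\[
\lambda_q=8^{q(q-1)/2},\qquad\text{so that}\qquad\lambda_{q+1}=8^q\lambda_q .
\]
We write $\lambda_q^{o(1)}$ for a deterministic factor which is at most $C_\epsilon\lambda_q^\epsilon$ for every $\epsilon>0$. Examples are $\lambda_{q+1}/\lambda_q$ and $(Cq^4)^q$. The iteration starts at a universal index $q_0\ge3$, fixed in Lemma \ref{l:sum}. Put $Q_q=P_{\lambda_q}$ for $q\ge q_0$ and $Q_{q_0-1}=0$. In the rest of this section and in Section \ref{s:cauchy}, the subscript of $\Gamma_q$ denotes the stage of the iteration.

Let $\se(x)=(\sqrt2\sin2\pi x_2,0,0)$, and fix a smooth function $\zeta$ with $\zeta(0)=0$ and $\zeta=1$ on $[1,\infty)$. For a parameter $A\ge1$, which will distinguish the solutions, set
\[
u_{q_0}=A\zeta\se,\qquad R_{q_0}=A\zeta'\cA\se,\qquad\Gamma_{q_0-1}=0 .
\]
This triple solves \eqref{e:ER}, because $\dv(\se\otimes\se)=0$.

Suppose that $(u_q,R_q,\Gamma_{q-1})$ solves \eqref{e:ER}, that $u_q(0)=Q_{q-1}\uin$, and that $u_q$ and $R_q$ have degrees at most $2\lambda_q$ and $4\lambda_q$. We select a continuous adapted coefficient $\Gamma_q$, solenoidal and of degree at most $2\lambda_q$, and a continuous adapted process $h_q\ge1$, such that
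\begin{equation}\label{e:H}
\|\Gamma_q-\Gamma_{q-1}\|_{\cC^{-1}}\le C_\Gamma\,\lambda_{q-1}^{\sigma-1}h_q^\rho .
\end{equation}
Here $C_\Gamma\ge1$ depends only on $C_G$. Two different selections will be made, in Sections \ref{s:mart} and \ref{s:cauchy}. By \eqref{e:A}, Proposition \ref{p:sto} applies with $\lambda=\lambda_q$ and
\[
H=\Gamma_q-\Gamma_{q-1},\qquad z_0=(Q_q-Q_{q-1})\uin,\qquad\kappa=\kappa_q:=\big(CC_\Gamma\,q^2\lambda_q^2\lambda_{q-1}^{\sigma-1}h_q^\rho\big)^{2/3},
\]
where $C\ge1$ is universal. To its output we apply Proposition \ref{p:main} with $M=2^q$. This yields a triple $(u_{q+1},R_{q+1},\Gamma_q)$ with the same properties at stage $q+1$.

Given $\beta\in(0,\beta_*)$, we call $m\ge4$ \emph{admissible} if
\[
\frac6m<\beta_*-\beta\qquad\text{and}\qquad\vartheta:=\frac{2\rho}3\Big(1+\frac1m\Big)<1 .
\]
All large $m$ are admissible, and the construction does not depend on $\beta$ or $m$. Put
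\[
a_q=a_{\lambda_q}[u_q,R_q],\qquad\sh_q=\max_{q_0\le j\le q}\nn{h_j}_m,\qquad\sh=\sup_q\sh_q .
\]

\begin{lemma}\label{l:sum}
The index $q_0$ can be chosen so that, for all $\beta\in(0,\beta_*)$ and all admissible $m$,
\begin{gather}
\frac{\nn{a_{q+1}}_m}{\lambda_{q+1}}+\nn{u_{q+1}-u_q}_{L^\infty,m}+\lambda_q\nn{u_{q+1}-u_q}_{\cC^{-1},m}\le C2^{-q}\lambda_{q+1}^{-\beta}(A+\sh_q^\vartheta),\label{e:inc}\\
\sum_{q\ge q_0}\nn{\langle u_{q+1}-u_q,\se\rangle}_m\le\frac A4+C\sh^\vartheta .\label{e:low}
\end{gather}
The constant $C$ depends only on $\beta,m,\sigma,\rho,C_G$ and $\uin$.
\end{lemma}

\begin{proof}
Let $n_q=\nn b_m$, where $b$ is the process of Proposition \ref{p:sto} at stage $q$. By \eqref{e:tail}, \eqref{e:A} and the identity $\frac23(1+\sigma)=1-\beta_*$,
\[
\lambda_q^2\|\cA z_0\|_{L^\infty}\le\lambda_q^{1-\beta_*+o(1)},\qquad\kappa_q\le\lambda_q^{1-\beta_*+o(1)}h_q^{2\rho/3}.
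\]
Since $\frac{2\rho}3(m+1)=\vartheta m<m$, Jensen's inequality gives $\nn{h_q^{2\rho/3}}_{m+1}^{1+1/m}\le\sh_q^\vartheta$. Hence, by \eqref{e:s2},
\begin{equation}\label{e:nq}
n_q\le C\lambda_q^{1-\beta_*+5/m}\,\sh_q^\vartheta .
\end{equation}
Let $x_q=\nn{a_q}_m$ and $d_q=\lambda_q\nn{u_{q+1}-u_q}_{L^\infty,m}+\lambda_q^2\nn{u_{q+1}-u_q}_{\cC^{-1},m}$. The supremum in \eqref{e:m2} costs at most a factor $2$ in $\nn\cdot_m$. So \eqref{e:s1} and \eqref{e:m2} give the linear recursion
\[
4^{-q}x_{q+1}+d_q\le C_0q^4(x_q+n_q),
\]
with a universal $C_0\ge1$. Let $\ell_q=(C_0q^4)^q=\lambda_q^{o(1)}$. As $\lambda_{q+1}^{2/3}=4^q\lambda_q^{2/3}$, induction yields
\[
4^{-q}x_{q+1}+d_q\le\ell_q\lambda_q^{2/3}\Big(\lambda_{q_0}^{-2/3}x_{q_0}+\sum_{j=q_0}^q\lambda_j^{-2/3}n_j\Big).
\]
We have $x_{q_0}\le C_1\lambda_{q_0}A$ with $C_1$ universal. Using \eqref{e:nq} and $\beta_*\le1/3$, we conclude that
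\begin{equation}\label{e:dq}
4^{-q}x_{q+1}+d_q\le C_1\ell_q\lambda_q^{2/3}\lambda_{q_0}^{1/3}A+C\lambda_q^{1-\beta_*+6/m}\,\sh_q^\vartheta .
\end{equation}
Fix $q_0$ such that $C_1\sum_{q\ge q_0}\ell_q/\lambda_q\le1/4$. Dividing \eqref{e:dq} by $\lambda_q$ gives \eqref{e:inc}. Since $P_1\se=\se$, we have $|\langle f,\se\rangle|\le\|f\|_{\cC^{-1}}$. Dividing \eqref{e:dq} by $\lambda_q^2$ and summing therefore gives \eqref{e:low}.
\end{proof}

\begin{lemma}\label{l:lim}
Suppose that $\sh<\infty$ for all large $m$. Then almost surely $u_q$ converges in every $C^\beta$, $\beta<\beta_*$, locally uniformly in time. The limit $u$ is adapted, $u(0)=\uin$, and for admissible $m$
\begin{equation}\label{e:lim}
\nn u_{C^\beta,m}\le C(A+\sh^\vartheta),\qquad\nn{\langle u,\se\rangle-A\zeta}_m\le\frac A4+C\sh^\vartheta .
\end{equation}
If moreover $\langle\Gamma_q,\varphi\rangle\to\langle\Gamma,\varphi\rangle$ almost surely in $L^2_{\rm loc}([0,\infty);\ell^2)$ for each smooth $\varphi$, then $\dif u+\mP\dv(u\otimes u)\,\dif t=\Gamma\,\dif W$ in the weak sense.
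\end{lemma}

\begin{proof}
By Bernstein's inequality, $\|u_{q+1}-u_q\|_{C^\beta}\lesssim\lambda_{q+1}^\beta\|u_{q+1}-u_q\|_{L^\infty}$. So the convergence and \eqref{e:lim} follow from Lemma \ref{l:sum}. Also $\|R_q\|_{L^\infty}\le(a_q/\lambda_q)^2$, which tends to zero in $\nn\cdot_{m/2}$ by \eqref{e:inc}. Thus every term in the weak form of \eqref{e:ER} converges in probability.
\end{proof}

We shall close the estimates with the following observation. If $\vartheta<1$ and $A\ge1$, then
\begin{equation}\label{e:rec}
N_0\le CA,\quad N_{n+1}\le C(A+N_n^\vartheta)\qquad\Longrightarrow\qquad\sup_nN_n\le C'A,
\end{equation}
where $C'$ is any constant with $C(1+C'^{\,\vartheta})\le C'$.

\subsection{Proof of Theorem \ref{t:1}(1)}\label{s:mart}

\emph{Step 1: the equation with delay.}
Let $y$ be a continuous adapted $\X$-valued process with $\nn y_{C^\gamma,m}<\infty$ for all $m$. Select
\[
\Gamma_q=Q_qG(y),\qquad h_q=1+\|y\|_{C^\gamma}.
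\]
Condition \eqref{e:H} follows from \eqref{e:tail} and Assumption \ref{a:1}; for $q=q_0$ we enlarge $C_\Gamma$. Lemma \ref{l:lim} provides a solution $u=\mathcal S(y)$ of
\[
\dif u+\mP\dv(u\otimes u)\,\dif t=G(y)\,\dif W,\qquad u(0)=\uin .
\]
The map $\mathcal S$ is causal: if $y=y'$ on $[0,T]$ almost surely, the same is true of $\mathcal S(y)$ and $\mathcal S(y')$.

For $\delta>0$ put $u^0\equiv\uin$ and $u^{n+1}=\mathcal S\big(u^n((\cdot-\delta)^+)\big)$. By causality and induction, $u^{n+1}=u^n$ on $[0,n\delta]$. So $u^n$ converges to a solution $u^{(\delta)}$ of \eqref{1} in which $G(u(t))$ is replaced by $G(u((t-\delta)^+))$. By \eqref{e:lim}, the numbers $N_n=1+\nn{u^n}_{C^\gamma,m}$ satisfy the hypothesis of \eqref{e:rec}. Using \eqref{e:lim} again, together with Fatou's lemma, we obtain
\begin{equation}\label{e:unif}
\nn{u^{(\delta)}}_{C^\beta,m}\le C_{\beta,m}A\qquad\text{for all }\beta<\beta_*,\ m<\infty,
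\end{equation}
uniformly in $\delta$. For one fixed admissible $m$ we also get $\nn{\langle u^{(\delta)},\se\rangle-A\zeta}_m\le A/4+CA^\vartheta$. Hence there is $A_0$ such that, for $A\ge A_0$,
\begin{equation}\label{e:mean}
A/2\le\E\langle u^{(\delta)}(t),\se\rangle\le3A/2\qquad\text{for all }t\ge1 .
\end{equation}

\emph{Step 2: tightness.}
Let $\varphi$ range over the real Fourier basis of the solenoidal fields. The equation, \eqref{e:unif} and the Burkholder--Davis--Gundy inequality give
\begin{equation}\label{e:time}
\E|\langle u^{(\delta)}(t)-u^{(\delta)}(s),\varphi\rangle|^4\le C_{\varphi,A}|t-s|^2,\qquad|t-s|\le1 .
\end{equation}
For $\beta>\gamma$, closed balls of solenoidal $C^\beta$ fields are compact in $\X$. On such a ball, convergence in $\X$ is equivalent to convergence of all Fourier coefficients. By Kolmogorov's criterion and the Arzel\`a--Ascoli theorem, \eqref{e:unif} and \eqref{e:time} imply that the laws of $(u^{(\delta)},W)$ are tight on $\mathcal T_{[0,\infty)}$. Let $\mathbf Q$ be a limit point as $\delta\to0$. It inherits \eqref{e:unif} and \eqref{e:time} by lower semicontinuity, and \eqref{e:mean} by uniform integrability.

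\emph{Step 3: identification of the limit.}
We use the method of \cite{BO11}. On $\mathcal T_I$ let $\mathcal B_t$ be generated by $u(s)$ and $W(s)-W(s')$ with $s,s'\le t$. Put $W^k_{s,t}=W^k(t)-W^k(s)$ and
\[
M^\varphi_{s,t}=\langle u(t)-u(s),\varphi\rangle-\int_s^t\langle u\otimes u,\nabla\varphi\rangle\,\dif r .
\]
Let $N_{s,t}$ denote any of the functionals
\begin{gather*}
W^k_{s,t},\qquad W^k_{s,t}W^l_{s,t}-\delta_{kl}(t-s),\qquad M^\varphi_{s,t},\\
(M^\varphi_{s,t})^2-\int_s^t|\langle G(u),\varphi\rangle|^2\dif r,\qquad M^\varphi_{s,t}W^k_{s,t}-\int_s^t\langle G_k(u),\varphi\rangle\,\dif r .
\end{gather*}
A law on $\mathcal T_I$ satisfying \eqref{e:mom} is that of a martingale solution if and only if
\begin{equation}\label{e:mp}
\E[\Psi N_{s,t}]=0
\end{equation}
for all $s<t$, all these functionals, and all bounded $\mathcal B_s$-measurable $\Psi$. Indeed, if \eqref{e:mp} holds, L\'evy's theorem shows that the $W^k$ are independent Brownian motions for the augmented filtration. Expanding the square then gives $\E|M^\varphi_{s,t}-\int_s^t\langle G(u),\varphi\rangle\dif W|^2=0$. The converse is clear. It suffices to check \eqref{e:mp} for rational $s,t$, and for $\Psi$ in a countable multiplicative family of bounded continuous functions which generates $\mathcal B_s$ and contains $1$. So \eqref{e:mp} amounts to countably many identities.

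By Assumption \ref{a:1}, each $N_{s,t}$ is continuous on $\mathcal T_I$ and has polynomial growth. The law of $(u^{(\delta)},W)$ satisfies \eqref{e:mp} with the delayed coefficient. The delayed functionals have the same growth, and they converge to $N_{s,t}$ uniformly on compact sets as $\delta\to0$. By \eqref{e:unif} we can pass to the limit. Thus $\mathbf Q$ is the law of a martingale solution with $u(0)=\uin$ and \eqref{e:mom}. By \eqref{e:mean}, the values $A=4^nA_0$ give distinct laws of $u(1)$.\qed

\subsection{Proof of Theorem \ref{t:2}}
Take the solution just constructed, with $\uin=0$ and $A\ge A_0$, and extend $(u,W)$ by zero to negative times. Following \cite{HZZ22b,LZ25}, we form the Krylov--Bogoliubov averages
\[
\mathbf Q_T=\frac1T\int_0^T\operatorname{Law}\big(\mathsf S_\tau(u,W)\big)\,\dif\tau .
\]
The bounds \eqref{e:unif} and \eqref{e:time} are uniform in time. Hence these measures are tight on $\mathcal T_\R$. Let $\mathbf Q$ be a limit point as $T\to\infty$. It is shift invariant, since $\mathsf S_t$ is continuous and changes $\mathbf Q_T$ by at most $2|t|/T$ in total variation. It satisfies \eqref{e:mom}, and $\E_{\mathbf Q}\langle u(0),\se\rangle\ge A/2$ by \eqref{e:mean}. Each identity \eqref{e:mp} holds for $\mathsf S_\tau(u,W)$ as soon as $\tau\ge-s$, and so it holds for $\mathbf Q$. Thus $\mathbf Q$ is a stationary solution.

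Let $\mathcal I$ be the $\sigma$-field of shift invariant Borel sets. By the ergodic decomposition theorem, almost all of the conditional laws $\mathbf Q(\,\cdot\,|\mathcal I)$ are invariant and ergodic. We claim that almost all of them are solutions. Let $F\in\mathcal I$. It can be approximated in measure by sets $F_n\in\mathcal B_{T_n}$. The sets $\mathsf S_{s-T_n}^{-1}F_n$ belong to $\mathcal B_s$ and approximate $F$ equally well. So $F$ agrees up to a null set with a set in $\mathcal B_s$. It follows from \eqref{e:mp} that $\E_{\mathbf Q}[\Psi N_{s,t}|\mathcal I]=0$ almost surely. Only countably many identities are involved, which proves the claim.

Condition \eqref{e:mom} also reduces to countably many pairs $(\beta,m)$, so almost every component satisfies it. With positive probability a component has $\E\langle u(0),\se\rangle\ge A/2$. Hence for each $A\ge A_0$ there is an ergodic stationary solution with \eqref{e:mom} and $A/2\le\E\langle u(0),\se\rangle<\infty$. Letting $A\to\infty$ gives infinitely many distinct laws.\qed

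\section{Proof of the main iteration: Proposition \ref{p:main}}\label{s:it}

As in \cite{Ise18,BDSV19}, we first concentrate the stress on disjoint time intervals and then cancel it with transported Mikado flows. In place of gluing, we solve one equation with a damping which is switched on and off. This is related to the temporal correctors of \cite{CL22} and to the Newton step of \cite{GR24}. The switching times and the amplitudes are determined by an ordinary differential equation which reacts to the size of the input.

We write $a=a_\lambda[u,R]$, $a^*(t)=\sup_{[(t-1)^+,t]}a$, and
\[
p=\log_2\lambda\ge4,\qquad\mu=M^2\lambda,\qquad L=C_*p^2,\qquad\alpha(t)=La(t).
\]
The universal constant $C_*\ge1$ is chosen in Sections \ref{s:conc} and \ref{s:pert}. Until it is fixed, the implicit constants do not depend on it. We use the norms
\[
|f|_n=\sum_{|\mathbf j|\le n}\lambda^{-|\mathbf j|}\|\partial^{\mathbf j}f\|_{L^p},\qquad[f]_n=\sum_{|\mathbf j|\le n}\lambda^{-|\mathbf j|}\|\partial^{\mathbf j}f\|_{L^\infty}.
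\]
The embedding $W^{1,4}\subset L^\infty$ on cubes of side $1/\lambda$ and H\"older's inequality give $\|f\|_{L^\infty}\lesssim\lambda^{3/p}|f|_1=8|f|_1$. With the Leibniz rule, this yields for $1\le n\le4$
\begin{equation}\label{e:alg}
[f]_{n-1}\lesssim|f|_n,\qquad|f_1f_2|_n\lesssim|f_1|_n|f_2|_n .
\end{equation}
By Bernstein's inequality, $[\nabla u]_4\lesssim a$ and $[R]_5\lesssim a^2/\lambda^2$.

\subsection{The clock}
Fix a smooth $1$-periodic function $g$ which vanishes near the integers and has $\int_0^1g^2=1$. Define $\nu$ and $\theta$ by
\begin{equation}\label{e:clock}
\dot\nu=\alpha^2+\big(\tfrac12-g(\theta)^2\big)\nu^2,\qquad\dot\theta=\Theta:=\alpha+\nu,\qquad\nu(0)=\theta(0)=0 .
\end{equation}
From now on $g$ stands for $g(\theta(t))$.

\begin{lemma}\label{l:clock}
The solution of \eqref{e:clock} is global, $\nu(t)>0$ for $t>0$, and
\[
1\le\Theta\lesssim La^*,\qquad|\dot\nu|\lesssim\Theta^2 .
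\]
\end{lemma}

\begin{proof}
Positivity holds because $\dot\nu>0$ whenever $\nu=0$. The function $\Upsilon(\theta)=\int_0^\theta(g(s)^2-1)\,\dif s$ is periodic, hence bounded. For $y=e^{\Upsilon(\theta)}\nu$ we compute
\[
\dot y=e^{\Upsilon(\theta)}\big(\alpha^2-\tfrac12\nu^2+(g^2-1)\alpha\nu\big)\le c\,(C^2\alpha^2-y^2),
\]
with universal $c,C>0$. So there is no blow-up. For $t\le1$, comparison with a constant gives $y(t)\le Ca^*(t)L$. For $t>1$, the function
\[
s\longmapsto CLa^*(t)+\frac1{c(s-t+1)}
\]
is a supersolution on $(t-1,t]$ which is infinite at the left endpoint. Hence $y(t)\le CLa^*(t)+1/c$. Since $La^*\ge1$, the bound on $\Theta$ follows. The bound on $\dot\nu$ is immediate.
\end{proof}

\subsection{Concentration of the stress in time}\label{s:conc}
Let $\psi$ be the solenoidal solution of
\begin{equation}\label{e:psi}
\partial_t\psi+\mP(v\cdot\nabla\psi+\psi\cdot\nabla u)+\nu g^2\psi=-\mP\dv R,\qquad v:=u+\psi,\qquad\psi(0)=0 .
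\end{equation}
This is the Euler equation with a force and additional linear terms, whose coefficients are smooth in $x$ and continuous in $t$. The classical energy method \cite[Chapter 3]{MB02} gives a unique maximal solution $\psi\in C^1([0,T);C^\infty)$, and $T<\infty$ only if $\|\nabla\psi\|_{L^\infty}$ is unbounded on $[0,T)$. Put $D_t=\partial_t+v\cdot\nabla$.

We need a symmetric potential for $\psi$ with a good material derivative. As in \cite{Ise18}, it is obtained from a transport equation with a nonlocal term. For a symmetric matrix field $Z$ let $\tilde Z=Z-(\Delta^{-1}\dv\dv Z)\Id$, so that $f:=\mP\dv Z=\dv\tilde Z$. Define
\[
\mathcal KZ=\cR\dv\big((\cA f)\nabla u-(\nabla v)^T\tilde Z\big).
\]
The matrix $v\cdot\nabla(Z-\tilde Z)$ is a multiple of the identity, so it is annihilated by $\mP\dv$. Hence \eqref{e:i1} and \eqref{e:i2} give
\begin{equation}\label{e:K}
\mP\dv(v\cdot\nabla Z+\mathcal KZ)=\mP(v\cdot\nabla f+f\cdot\nabla u).
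\end{equation}
The operator $\mathcal K$ is linear, bounded on each $H^n$, and has symmetric values. By Picard iteration along the characteristics of $v$, the equation
\begin{equation}\label{e:Z}
D_tZ+\mathcal KZ+\nu g^2Z=-\cR\dv R,\qquad Z(0)=0,
\end{equation}
has a unique symmetric solution on $[0,T)$, smooth in $x$. By \eqref{e:K}, $\mP\dv Z$ solves \eqref{e:psi}, viewed as a linear equation with $v$ given. The $L^2$ energy estimate for the difference shows that
\begin{equation}\label{e:pZ}
\mP\dv Z=\psi .
\end{equation}

\begin{lemma}\label{l:Z}
If $C_*$ is large enough, then $T=\infty$ and
\begin{equation}\label{e:Zb}
\lambda\|\psi\|_{L^\infty}+\lambda^2[Z]_2\lesssim\frac\nu L,\qquad[\nabla v]_2\lesssim\frac\Theta L,\qquad\lambda^2\|D_tZ\|_{L^\infty}\lesssim\Theta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $X=\lambda|\psi|_4+\lambda^2|Z|_3$, so that $|\nabla v|_3\lesssim a+X$. If $D_tf+\nu g^2f=h$ and $n\le4$, then for almost every $t$
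\begin{equation}\label{e:tr}
\frac{\dif}{\dif t}|f|_n+\nu g^2|f|_n\le C|\nabla v|_3|f|_n+|h|_n ,
\end{equation}
with $C$ universal. To see this, differentiate the equation and use that the flow of $v$ preserves $L^p$ norms. The commutator terms have the form $\nabla^iv\,\nabla^{j-i+1}f$ with $1\le i\le j\le n$. They are estimated by \eqref{e:alg}, placing the first factor in $L^\infty$ if $i\le3$ and the second if $i=4$.

Since $\dv(v\cdot\nabla\psi)=\dv(\psi\cdot\nabla v)$, equation \eqref{e:psi} has this form with
\[
h=-\psi\cdot\nabla u+\nabla\pi-\mP\dv R,\qquad\Delta\pi=\dv\big(\psi\cdot\nabla(u+v)\big)=\partial_i\psi^j\,\partial_j(u+v)^i .
\]
By \eqref{e:CZ} and \eqref{e:alg}, the two expressions for $\Delta\pi$ give respectively
\[
\|\nabla\pi\|_{L^p}\lesssim p(a+X)\|\psi\|_{L^p},\qquad\lambda^{-1}|\nabla^2\pi|_3\lesssim p(a+X)|\psi|_4 .
\]
Therefore $\lambda|h|_4\lesssim p(a+X)X+pa^2$. For \eqref{e:Z}, the same two estimates give
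\begin{equation}\label{e:KZ}
\lambda^2|\mathcal KZ|_3+\lambda^2|\cR\dv R|_3\lesssim p^2(a+X)X+pa^2 .
\end{equation}
Altogether $\dot X+\nu g^2X\le C_2p^2(a^2+X^2)$, with $C_2$ universal. Take $C_*\ge2C_2$. Then $Y=LX$ and $\nu$ satisfy
\[
\dot Y\le\alpha^2+\tfrac12Y^2-(\nu g^2)Y,\qquad\dot\nu=\alpha^2+\tfrac12\nu^2-(\nu g^2)\nu,\qquad Y(0)=\nu(0)=0 .
\]
Gronwall's lemma for $(Y-\nu)^+$ yields $LX\le\nu$ on $[0,T)$. By \eqref{e:alg} this gives the first two bounds in \eqref{e:Zb}, and so $T=\infty$. Finally, by \eqref{e:Z}, \eqref{e:KZ} and \eqref{e:alg},
\[
\lambda^2\|D_tZ\|_{L^\infty}\lesssim p^2(a^2+X^2)+\nu X\lesssim\Theta^2 .\qedhere
\]
\end{proof}

\subsection{The perturbation}\label{s:pert}
Let $t_j=\theta^{-1}(j)$ for $j\ge0$. By Lemma \ref{l:clock} these times are finite and tend to infinity. On $[t_j,t_{j+1})$ define the volume preserving map $\Phi$ by
\[
D_t\Phi=0,\qquad\Phi(t_j,x)=x .
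\]
Its Jacobian matrix $J$ satisfies $D_tJ=-J(\nabla v)^T$. Differentiating this equation twice in $x$, we find
\[
[J(t)-\Id]_2\lesssim\int_{t_j}^t[\nabla v]_2\big(1+[J-\Id]_2\big)\,\dif s .
\]
Now $\int_{t_j}^{t_{j+1}}\Theta\,\dif s=1$. So \eqref{e:Zb} and Gronwall's lemma give
\begin{equation}\label{e:J}
[J-\Id]_2\lesssim L^{-1},\qquad\|D_tJ\|_{L^\infty}\lesssim\Theta .
\end{equation}
Since $\det J=1$, the same bounds hold for $J^{-1}$. For $t>0$ define the symmetric matrix
\[
E=J\Big(\Id+\frac{\lambda^2}\nu Z\Big)J^T .
\]
By \eqref{e:Zb} and \eqref{e:J}, $[E-\Id]_2\lesssim1/L\le1/C_*$. We now fix $C_*$ so large that $E$ takes values in the ball of Lemma \ref{l:mik}. With the notation of Appendix \ref{s:app}, put
\[
c_\xi=\frac{\nu g}\lambda\,\gamma_\xi(E),\qquad\tau_\xi=J^{-1}\xi,\qquad\xi\in\Lambda .
\]
By Lemma \ref{l:mik},
\begin{equation}\label{e:can}
\sum_\xi c_\xi^2\,\tau_\xi\otimes\tau_\xi=\frac{\nu^2g^2}{\lambda^2}J^{-1}EJ^{-T}=\frac{\nu^2g^2}{\lambda^2}\Id+\nu g^2Z .
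\end{equation}
For a fixed smooth antisymmetric field $V$ on $\T^3$ write $\widehat V=\mu^{-1}J^{-1}V(\mu\Phi)J^{-T}$. This is a periodic antisymmetric field, because $\mu$ is an integer. By \eqref{e:i3} and \eqref{e:VU},
\begin{equation}\label{e:hat}
\dv\widehat V_\xi=\phi_\xi(\mu\Phi)\,\tau_\xi,\qquad\dv\widehat U_\xi=\big(\phi_\xi^2(\mu\Phi)-1\big)\tau_\xi .
\end{equation}
The perturbation is $w=\dv B$, where $B=\sum_\xi c_\xi\widehat V_\xi$. It is solenoidal, and $w=w^{(p)}+w^{(c)}$ with
\[
w^{(p)}=\sum_\xi c_\xi\,\phi_\xi(\mu\Phi)\,\tau_\xi,\qquad w^{(c)}=\sum_\xi\widehat V_\xi^T\nabla c_\xi .
\]
The factor $g$ vanishes near every $t_j$, including $t_0=0$. Hence $B\in C^1([0,\infty);C^\infty)$ and $w(0)=0$.

\subsection{Estimate of $w$}
By Lemma \ref{l:clock}, \eqref{e:Zb} and \eqref{e:J},
\[
\nu|D_tE|\lesssim\nu|D_tJ|+\lambda^2|D_tZ|+|\dot\nu|\,\frac{\lambda^2|Z|}\nu\lesssim\Theta^2 .
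\]
Also $|\frac{\dif}{\dif t}(\nu g)|\lesssim\Theta^2$. Thus no lower bound on $\nu$ is needed, and the chain rule gives
\begin{equation}\label{e:c}
[c_\xi]_2\lesssim\frac\Theta\lambda,\qquad\|D_tc_\xi\|_{L^\infty}\lesssim\frac{\Theta^2}\lambda .
\end{equation}
Since $D_t\Phi=0$ and $\mu\ge\lambda$, we have for $V=V_\xi$ and $V=U_\xi$
\begin{equation}\label{e:V}
\|\widehat V\|_{L^\infty}\lesssim\frac1\mu,\qquad\|\nabla\widehat V\|_{L^\infty}\lesssim1,\qquad\|D_t\widehat V\|_{L^\infty}\lesssim\frac\Theta\mu .
\end{equation}
Consequently
\begin{equation}\label{e:w}
\begin{gathered}
\|B\|_{L^\infty}\lesssim\frac\Theta{\lambda\mu},\qquad\|D_tB\|_{L^\infty}\lesssim\frac{\Theta^2}{\lambda\mu},\\
\|w^{(p)}\|_{L^\infty}\lesssim\frac\Theta\lambda,\qquad\|w^{(c)}\|_{L^\infty}\lesssim\frac\Theta\mu,\qquad\|\nabla w\|_{L^\infty}\lesssim\frac{\mu\Theta}\lambda=M^2\Theta .
\end{gathered}
\end{equation}

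\subsection{The new Reynolds stress}
Let $\tilde u=v+w$ and $\tilde R=R_{\rm lin}+R_{\rm cor}+R_{\rm osc}$, where
\begin{align*}
R_{\rm lin}&=D_tB-(\nabla v)^TB+B\nabla v,\\
R_{\rm cor}&=w\otimes w-w^{(p)}\otimes w^{(p)},\\
R_{\rm osc}&=\sum_\xi\widehat U_\xi\nabla(c_\xi^2\tau_\xi).
\end{align*}
By \eqref{e:i1} and \eqref{e:i2}, $\partial_tw+v\cdot\nabla w+w\cdot\nabla v=\dv R_{\rm lin}$. The $\phi_\xi$ have disjoint supports, so \eqref{e:can} and \eqref{e:hat} give
\[
w^{(p)}\otimes w^{(p)}=\frac{\nu^2g^2}{\lambda^2}\Id+\nu g^2Z+\sum_\xi(\dv\widehat U_\xi)\otimes(c_\xi^2\tau_\xi).
\]
The first term is constant in $x$. By \eqref{e:i2}, the divergence of the last sum is $\dv R_{\rm osc}$. Using \eqref{e:pZ}, we obtain
\[
\partial_tw+\mP\dv(\tilde u\otimes\tilde u-v\otimes v)=\mP\dv\tilde R+\nu g^2\psi .
\]
We add \eqref{e:psi}, noting that $v\cdot\nabla\psi+\psi\cdot\nabla u=\dv(v\otimes v-u\otimes u)$. The damping term cancels, and
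\begin{equation}\label{e:til}
\partial_t(\tilde u-u)+\mP\dv(\tilde u\otimes\tilde u-u\otimes u)=\mP\dv(\tilde R-R).
\end{equation}
By \eqref{e:Zb}, \eqref{e:J} and \eqref{e:c}--\eqref{e:w}, each of the three parts of $\tilde R$ is $\lesssim\Theta^2/(\lambda\mu)$ in $L^\infty$. Since $\lambda'^2/(\lambda\mu)=M^4$,
\begin{equation}\label{e:tb}
\|\nabla\tilde u\|_{L^\infty}+\lambda'\|\tilde R\|_{L^\infty}^{1/2}\lesssim M^2\Theta .
\end{equation}

\subsection{Mollification and conclusion}
Define
\[
u'=P_{\lambda'}\tilde u,\qquad R'=P_{\lambda'}\tilde R+u'\otimes u'-P_{\lambda'}(\tilde u\otimes\tilde u).
\]
These paths are continuous and have the required degrees. As $\lambda'\ge8\lambda$, the operator $P_{\lambda'}$ fixes $u$, $u\otimes u$ and $R$. So $u'(0)=u(0)$, and applying $P_{\lambda'}$ to \eqref{e:til} gives \eqref{e:m1}. By \eqref{e:tb} and \eqref{e:cet}, $a_{\lambda'}[u',R']\lesssim M^2\Theta$. Moreover
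\[
u'-u=P_{\lambda'}(\psi+w)=P_{\lambda'}\mP\dv(Z+B).
\]
Hence \eqref{e:Zb}, \eqref{e:w} and \eqref{e:A} give $\lambda\|u'-u\|_{L^\infty}+\lambda^2\|u'-u\|_{\cC^{-1}}\lesssim\Theta$. Estimate \eqref{e:m2} now follows from Lemma \ref{l:clock}.

Finally, $\nu,\theta,\psi,Z$ and $\Phi$ are the unique solutions of forward evolution equations. On $[0,t]$ they are therefore determined by $(u,R)|_{[0,t]}$. By the usual stability estimates, $\nu,\theta,\psi,Z$ and the flow of $v$ depend continuously on this restriction, with all their spatial derivatives. The times $t_j$ are Borel functions of $\theta$. This proves the last assertion of Proposition \ref{p:main}.\qed

\section{Probabilistically strong solutions of the Cauchy problem}\label{s:cauchy}

We prove Theorem \ref{t:1}(2). We work with the augmented filtration of $W$. Following the idea of \cite{LZ25}, we evaluate the noise coefficient at the velocity which has just been constructed. That is, in Section \ref{s:setup} we select
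\[
\Gamma_q=Q_qG(u_q),\qquad h_q=1+\|u_q\|_{C^\gamma}+\lambda_{q-1}^{1-\sigma}\|u_q-u_{q-1}\|_{\cC^{-3/4}},
\]
where the last term is omitted for $q=q_0$. For $q>q_0$,
\[
\Gamma_q-\Gamma_{q-1}=(Q_q-Q_{q-1})G(u_q)+Q_{q-1}\big(G(u_q)-G(u_{q-1})\big).
\]
So \eqref{e:H} follows from \eqref{e:tail}, Assumptions \ref{a:1} and \ref{a:2}, and $\rho\ge1$. For $q=q_0$ we again enlarge $C_\Gamma$.

Since $\beta_*+\sigma\ge1/3$, we can choose $\beta\in(\gamma,\beta_*)$ with $\beta+\sigma\ge1/4$. Let $m$ be admissible. By interpolation,
\[
\|f\|_{\cC^{-3/4}}\lesssim\|f\|_{L^\infty}^{1/4}\|f\|_{\cC^{-1}}^{3/4}\le\lambda_q^{-3/4}\big(\|f\|_{L^\infty}+\lambda_q\|f\|_{\cC^{-1}}\big).
\]
Thus \eqref{e:inc} gives
\[
\lambda_q^{1-\sigma}\nn{u_{q+1}-u_q}_{\cC^{-3/4},m}\le C\lambda_q^{1/4-\sigma-\beta}(A+\sh_q^\vartheta)\le C(A+\sh_q^\vartheta).
\]
Summing \eqref{e:inc} over the stages up to $q$, with Bernstein's inequality, also gives $\nn{u_{q+1}}_{C^\gamma,m}\le C(A+\sh_q^\vartheta)$. Therefore
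\[
\sh_{q_0}\le CA,\qquad\sh_{q+1}\le C(A+\sh_q^\vartheta).
\]
By \eqref{e:rec}, $\sh\le C_mA$ for all large $m$.

Lemma \ref{l:lim} now yields an adapted limit $u$ with $u(0)=\uin$ and \eqref{e:mom}. Almost surely $u_q\to u$ in $\X$, locally uniformly in time. By Assumption \ref{a:1} and dominated convergence, $\langle\Gamma_q,\varphi\rangle\to\langle G(u),\varphi\rangle$ almost surely in $L^2_{\rm loc}([0,\infty);\ell^2)$. So $u$ is a probabilistically strong solution of \eqref{1}. For large $A$, the second bound in \eqref{e:lim} gives $A/2\le\E\langle u(1),\se\rangle\le3A/2$. Varying $A$, we obtain infinitely many distinct laws.\qed

\section{Scaling laws and sharpness: proof of Theorem \ref{t:3}}\label{s:sharp}

\subsection{The flux identity}
Let $\eta(h)=f_1(|h|)\Id+f_2(|h|)\,h\otimes h$ be smooth and compactly supported on $\R^3$. Its Fourier transform has the same form, so convolution with $\eta$ preserves solenoidal fields. For a continuous solenoidal field $u$, with increments $\delta_hu=u(\cdot+h)-u$, put
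\[
F_\eta(u)=\int_{\R^3}\int_{\T^3}\partial_l\eta^{ij}(h)\,\delta_hu^i\,\delta_hu^j\,\delta_hu^l\,\dif x\,\dif h .
\]
Expand the product of the increments. The two terms in which all factors are evaluated at the same point cancel. The terms $u^i(x)u^j(x)u^l(x+h)$ and $u^i(x+h)u^j(x+h)u^l(x)$ contribute nothing, because $\dv u=0$. Since $\eta$ is even and symmetric, each of the other four terms contributes $-\langle u\otimes u,\nabla(\eta*u)\rangle$. Applying It\^o's formula to the Fourier coefficients of a solution and summing, we obtain
\begin{equation}\label{e:ito}
\dif\langle u,\eta*u\rangle=-\tfrac12F_\eta(u)\,\dif t+\sum_k\langle G_k(u),\eta*G_k(u)\rangle\,\dif t+2\sum_k\langle\eta*u,G_k(u)\rangle\,\dif W^k .
\end{equation}
For a stationary solution with \eqref{e:mom} we may take expectations. This gives the K\'arm\'an--Howarth--Monin relation (compare \cite{BCPW19})
\begin{equation}\label{e:KHM}
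\E F_\eta(u(0))=2\,\E\sum_k\langle G_k(u(0)),\eta*G_k(u(0))\rangle .
\end{equation}

Fix a smooth radial probability density $\varrho$ supported in $\{|h|\le1/2\}$. We write $\varrho_r=r^{-3}\varrho(\cdot/r)$ and $\eta_r=(\varrho_r*\varrho_r)\Id$. The Fourier transform of $\varrho_r$ is at least $1/2$ on a ball of radius comparable to $1/r$. So \eqref{e:nd} implies, for small $r$,
\begin{equation}\label{e:Ir}
I_r:=\E\sum_k\|\varrho_r*G_k(u(0))\|_{L^2}^2\ge c'r^{-2\sigma}.
\end{equation}

\subsection{Proof of (1)}
By \eqref{e:mom}, $S_p(r)\le C_{p,\beta}r^{p\beta}$ for all $p>0$ and $\beta<\beta_*$. By \eqref{e:KHM},
\[
2I_r=\E F_{\eta_r}(u(0))\lesssim r^{-1}S_3(r).
\]
Hence $S_3(r)\ge c''r^{1-2\sigma}=c''r^{3\beta_*}$. For $p\ge3$ we conclude from $S_p\ge S_3^{p/3}$. For $p<3$, write $3=sp+6(1-s)$ with $s\in(0,1)$. H\"older's inequality gives $S_3\le S_p^sS_6^{1-s}$, and so
\[
S_p(r)^s\ge c_\beta\,r^{3\beta_*-6(1-s)\beta}.
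\]
The exponent tends to $sp\beta_*$ as $\beta\uparrow\beta_*$.

\subsection{Proof of (2)}
We choose a kernel which sees only longitudinal increments, in the spirit of \cite{BCPW19,Nov24}. Let $f_2$ be smooth, compactly supported and constant near $0$, and let $f_1(s)=2\int_s^\infty\tau f_2(\tau)\,\dif\tau$. With $n=h/|h|$, we have for $y\in\R^3$
\[
\partial_l\eta^{ij}(h)\,y^iy^jy^l=\big(f_1'+2|h|f_2\big)(n\cdot y)|y|^2+|h|^2f_2'\,(n\cdot y)^3=|h|^2f_2'\,(n\cdot y)^3 .
\]
Thus $\E F_\eta(u(0))=4\pi\int_0^\infty s^4f_2'(s)S_\parallel(s)\,\dif s$. The function $S_\parallel$ is continuous. Let $f_2$ approach $\mathbf 1_{[0,r]}$ through non-increasing cut-offs. Then the last integral tends to $-4\pi r^4S_\parallel(r)$, and $\eta$ tends in $L^1$ to
\[
\big((r^2-|h|^2)\Id+h\otimes h\big)\mathbf 1_{\{|h|\le r\}}=:\tfrac{4\pi}5r^5\,\bar\eta_r(h).
\]
Here $\bar\eta_r=r^{-3}\bar\eta_1(\cdot/r)$ and $\int\bar\eta_1=\Id$. So \eqref{e:KHM} becomes
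\[
\frac{S_\parallel(r)}r=-\frac25\,\E\sum_k\langle G_k(u(0)),\bar\eta_r*G_k(u(0))\rangle .
\]
By dominated convergence, the right-hand side tends to $-\frac45\varepsilon$ as $r\to0$.

\subsection{Proof of (3)}
Suppose that such a solution exists. We may assume $\beta<1$. Then $|F_{\eta_r}(u)|\lesssim r^{3\beta-1}\|u\|_{C^\beta}^3$ and $3\beta-1>-2\sigma$. By \eqref{e:Ir},
\[
I_r^{-1}\int_0^1|F_{\eta_r}(u)|\,\dif t\to0\qquad\text{almost surely as }r\to0 .
\]

Assume first that $\varepsilon=\infty$, so that $I_r\to\infty$. Integrate \eqref{e:ito} with $\eta=\eta_r$ over $[0,1]$ and divide by $I_r$. The left-hand side and the flux term tend to zero. The martingale term has quadratic variation at most $4I_r^{-1}\int_0^1\|u\|_{L^2}^2\dif t$, so it tends to zero in probability. The remaining term equals $1$, a contradiction.

Assume now that $\varepsilon<\infty$. Then \eqref{e:nd} forces $\sigma=0$ and $\varepsilon>0$, and $I_r\to2\varepsilon$. Letting $r\to0$ in \eqref{e:ito}, we find for $\mathcal E=\|u\|_{L^2}^2$ that
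\[
\dif\mathcal E=2\varepsilon\,\dif t+2\sum_k\langle u,G_k\rangle\,\dif W^k,\qquad\sum_k\langle u,G_k\rangle^2\le2\varepsilon\mathcal E .
\]
By It\^o's formula, the drift of $y=(1+\mathcal E)^{1/2}$ lies between $\varepsilon y^{-3}$ and $\varepsilon$, and its diffusion coefficient is bounded. So $y(1)-y(0)$ is integrable and has positive mean. On the other hand, stationarity gives $\E[y(1)\wedge n-y(0)\wedge n]=0$ for every $n$. These variables are dominated by $|y(1)-y(0)|$, so $\E[y(1)-y(0)]=0$. This contradiction completes the proof.\qed

\appendix
\section{Mikado flows}\label{s:app}

We use the building blocks of \cite{DaS17} in the following form; see also \cite[Section 6]{BV19}.

\begin{lemma}\label{l:mik}
There are a finite set $\Lambda\subset\mathbb Q^3\setminus\{0\}$, a closed ball centred at $\Id$ in the space of symmetric matrices, and smooth functions $\gamma_\xi$, $\xi\in\Lambda$, on this ball, such that
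\[
E=\sum_{\xi\in\Lambda}\gamma_\xi(E)^2\,\xi\otimes\xi
\]
for every $E$ in the ball. Moreover, there are functions $\phi_\xi\in C^\infty(\T^3)$ with pairwise disjoint supports and
\[
\xi\cdot\nabla\phi_\xi=0,\qquad\int_{\T^3}\phi_\xi\,\dif x=0,\qquad\int_{\T^3}\phi_\xi^2\,\dif x=1 .
\]
\end{lemma}

The fields $\phi_\xi\xi$ and $(\phi_\xi^2-1)\xi$ are solenoidal. So $V_\xi=\cA(\phi_\xi\xi)$ and $U_\xi=\cA((\phi_\xi^2-1)\xi)$ are smooth and antisymmetric, and
\begin{equation}\label{e:VU}
\dv V_\xi=\phi_\xi\,\xi,\qquad\dv U_\xi=(\phi_\xi^2-1)\,\xi .
\end{equation}
These objects are fixed once and for all, and their norms count as universal constants.

\end{document}
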